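\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\g}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
\rule{15cm}{1.5pt}\vspace{.8cm}

{\LARGE\bf Runge approximation and proper harmonic\\[.4cm]
maps into curved manifolds.}\vspace{.5cm}

\rule{15cm}{1.5pt}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $M$ be any open Riemannian manifold and $N$ a complete manifold of non-positive
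curvature. We prove the Runge approximation theorem for harmonic maps from $M$ into $N$.
In particular, every continuous map $M\to N$ is homotopic to a harmonic one, and every
flat vector bundle over $M$ has a harmonic metric. We also show that $M$ admits a proper
harmonic map into every Cartan--Hadamard manifold of dimension at least two. Finally, we
determine the complete manifolds of non-negative curvature which receive a proper harmonic
map from the unit disk. For surfaces, this answers a question of A.~Alarc\'on and
J.A.~G\'alvez.
\end{abstract}

\section{Introduction.}

Harmonic functions on an open Riemannian manifold satisfy the Runge approximation theorem,
as Lax \cite{La} and Malgrange \cite{Ma} showed in 1956. Greene and Wu \cite{GW} deduced
that every open Riemannian $m$-manifold has a proper harmonic embedding into $\R^{2m+1}$.
Schoen and Yau \cite{SY3} conjectured that the unit disk has no proper harmonic map into
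$\R^2$, but such maps exist \cite{Bo,FG}. Alarc\'on and G\'alvez \cite{AG} constructed
them on hyperbolic Riemann surfaces of any finite topology, and Alarc\'on--L\'opez
\cite{AL1} and Andrist--Wold \cite{AW} on every open Riemann surface; see also \cite{AL2}.

In all these results the target is flat and the equation is linear. For a target of
non-positive curvature and a compact source, the basic existence theorems are those of
Eells--Sampson \cite{ES}, Donaldson \cite{Do} and Corlette \cite{Co}. The extensions to
open sources known to us need some control at infinity: finite energy \cite{SY1}, a bound
on the tension of an initial map \cite{DW,LT}, or ends of a special type \cite{DM,Lo}.

We show that no such control is needed, and that the Runge theorem holds in this nonlinear
setting. Sources and targets will be smooth connected Riemannian manifolds of dimension at
least two. \emph{Open} means non-compact and without boundary, and the source is never
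assumed to be complete. A compact set $K\subseteq M$, possibly empty, is \emph{Runge} if no
component of $M\setminus K$ is relatively compact.

\begin{theorem}\label{t1}
Let $M$ be an open Riemannian manifold and $N$ a complete manifold of non-positive
sectional curvature. Let $u:M\to N$ be a continuous map which is harmonic in a neighborhood
of a Runge compact set $K$. Then, for every $\eps>0$, there exists a harmonic map
$\varphi:M\to N$ homotopic to $u$ such that
$$\dist(\varphi(x),u(x))<\eps,\qquad\mbox{for all }x\in K.$$
The same holds for maps twisted by any representation of $\pi_1(M)$ in the isometry group
of a Cartan--Hadamard manifold.
\end{theorem}

Twisted maps are recalled in Section \ref{s2}. As a consequence, we get

\begin{corollary}\label{c1}
Let $M$ and $N$ be as in Theorem \ref{t1}.
\begin{enumerate}
\item Every homotopy class of maps $M\to N$ contains a harmonic map, and even one with
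dense image.
\item For every isometric action of $\pi_1(M)$ on a Cartan--Hadamard manifold $X$ there is
an equivariant harmonic map $\widetilde M\to X$. In particular, every flat vector bundle
over $M$ has a harmonic metric.
\end{enumerate}
\end{corollary}

Over a closed manifold, by contrast, only semisimple flat bundles have harmonic metrics
\cite{Co}.

Our second result concerns properness. Collin--Rosenberg \cite{CR} and
G\'alvez--Rosenberg \cite{GR} found harmonic diffeomorphisms from $\C$ onto the hyperbolic
plane and onto other Cartan--Hadamard surfaces. If one only asks for a proper map, both
manifolds can be arbitrary.

\begin{theorem}\label{t2}
Every open Riemannian manifold $M$ admits a proper harmonic map into every
Cartan--Hadamard manifold $X$ with $\dim X\geq2$. If $\dim X\geq2\dim M+1$, the map can be
taken to be an embedding.
\end{theorem}

Alarc\'on and G\'alvez \cite{AG} observed that $\R^2$ is the only complete flat surface
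which receives a proper harmonic map from a hyperbolic Riemann surface, and asked what
happens when the curvature is non-negative. We answer this in all dimensions. A manifold is
\emph{hyperbolic} if it carries a non-constant positive superharmonic function. An end is
\emph{cylindrical} if it is isometric to a product $H\times[0,\infty)$ with $H$ closed.

\begin{theorem}\label{t3}
Let $N$ be a complete open manifold of non-negative sectional curvature. The following are
equivalent:
\begin{enumerate}
\item some hyperbolic manifold admits a proper harmonic map into $N$,
\item the interior of every compact Riemannian manifold with non-empty boundary admits a
proper harmonic map into $N$,
\item $N$ has no cylindrical end.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{c2}
Let $N$ be a complete open surface of non-negative Gauss curvature. The unit disk, or the
interior of any given compact bordered Riemann surface, admits a proper harmonic map into
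$N$ if and only if $N$ contains no simple closed geodesic.
\end{corollary}

Section \ref{s2} collects the standard facts we use and the obstruction given by
cylindrical ends. In Section \ref{s3} we deduce the results above from two lemmas, which
are proved in Sections \ref{s4} and \ref{s5}. The first one enlarges the domain of a
harmonic map. In a Cartan--Hadamard manifold we write $|y|$ for the distance from $y$ to a
fixed point.

\begin{lemma}\label{l1}
Let $K$ be a Runge compact set in an open manifold $M$, and $\Omega\supseteq K$ a
relatively compact open domain with smooth boundary. Let $u$ be a continuous twisted map
from $M$ into a Cartan--Hadamard manifold $X$ which is harmonic near $K$. Given $\eps>0$,
there exists a harmonic twisted map $w$ on $\Omega$ satisfying:
\begin{enumerate}
\item $\dist(w,u)<\eps$ on $K$.
\item If $u$ is an ordinary map and $|u|>R$ on $M\setminus\Int K$ for a given $R>0$, then
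$|w|>R$ on $\Omega\setminus\Int K$, and $w,u$ are homotopic as maps from
$\Omega\setminus\Int K$ into $\{|y|>R\}$.
\end{enumerate}
\end{lemma}

The second one keeps the domain and pushes the image of its boundary outwards. It needs no
sign on the curvature.

\begin{lemma}\label{l2}
Let $N$ be a complete manifold with a convex exhaustion function $b$, and let
$t_0>\min b$. Assume that no component of a level set $\{b=t\}$, $t>t_0$, is a smooth
totally geodesic hypersurface. Let $\overline M$ be a compact manifold with interior $M$
and boundary $\partial M\neq\emptyset$, let $K\subseteq M$ be compact, and let
$u:\overline M\to N$ be a smooth harmonic map with $b\circ u>t_0$ on
$\overline M\setminus\Int K$. Given $t_1>t_0$ and $\eps>0$, there exists a smooth harmonic
map $w:\overline M\to N$ satisfying:
\begin{enumerate}
\item $\dist(w,u)<\eps$ on $K$,
\item $b\circ w>t_0$ on $\overline M\setminus\Int K$,
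\item $w|_{\partial M}$ and $u|_{\partial M}$ are homotopic in $\{b>t_0\}$,
\item $b\circ w>t_1$ on $\partial M$.
\end{enumerate}
\end{lemma}

In \cite{AG} a map is deformed by adding a harmonic function in one fixed direction. In a
curved target the equation is still linear for maps with values in one geodesic. To prove
Lemma \ref{l1} we first make $u$ constant on many regions which run out of $\Omega$. Inside
them we let the map travel along complete geodesics, each one in its own thin channel, so
as to cancel the tension. The resulting map may have a huge derivative, but non-positive
curvature allows us to correct it by an amount which does not depend on that derivative.
Lemma \ref{l2} is proved with rapidly oscillating boundary values, a real counterpart of
the Riemann--Hilbert method for holomorphic curves \cite{DF,FG}.

\section{Preliminaries.}\label{s2}

We write $m=\dim M$. Given a relatively compact smooth domain, $\G[\mu]$ denotes the Green
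potential of a function or measure $\mu$. Thus $\Delta\G[\mu]=-\mu$, with zero boundary
values. Recall that $\sup|\G[f]|\leq C\|f\|_{L^m}$, and that the potential of the area
measure of a compact smooth hypersurface is continuous up to the boundary.

Let $X$ be a Cartan--Hadamard manifold, that is, a complete simply connected manifold of
non-positive curvature. If $\pi_1(M)$ acts on $X$ by isometries, a \emph{twisted map} is a
section of the flat bundle $\widetilde M\times_{\pi_1(M)}X$, or equivalently an equivariant
map $\widetilde M\to X$. Locally it is an ordinary map. So its tension field $\tau(u)$ is
defined, and so is the function $\dist(u,w)$ for two twisted maps. Any two are homotopic
along geodesics. A map $u:M\to N$ lifts to a twisted map into $\widetilde N$, and every
twisted map for the same action projects to a map homotopic to $u$. Hence it suffices to
prove Theorem \ref{t1} for twisted maps.

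We use the following classical facts.
\begin{itemize}
\item On a compact smooth domain, each of whose components has boundary, there is a
harmonic twisted map with the boundary values of any given Lipschitz twisted map. It is
obtained by minimizing the energy, it is continuous up to the boundary, and it is smooth up
to the boundary if the boundary values are smooth \cite{Ha,HKW,KS}.
\item For any target, locally uniform limits of harmonic maps are harmonic. A continuous
weakly harmonic map of finite energy with smooth boundary values is smooth up to the
boundary \cite{HKW,SU}.
\item Let $v,w$ be twisted maps into $X$, with $w$ harmonic. Put $d=\dist(v,w)$ and
$V=\exp_v^{-1}w$, and let $P$ be the parallel transport along the geodesic from $w$ to $v$.
Then $|\nabla d|\leq|dv-P\,dw|$, and the second variation formula gives (see \cite{SY2})
\begin{equation}\label{dist}
\Delta\frac{d^2}{2}\geq|dv-P\,dw|^2-\g{V}{\tau(v)},\qquad \Delta d\geq-|\tau(v)|
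\end{equation}
as distributions. This also holds if $v$ is continuous and is smooth on each closed side of
a hypersurface $S$. Then $\tau(v)$ is a measure, whose part on $S$ is the jump of the
normal derivative of $v$.
\end{itemize}

The linear ingredient of Lemma \ref{l1} is the duality argument of \cite{La,Ma}.

\begin{lemma}\label{l3}
Let $W\subseteq M$ be a connected open set not contained in $\overline\Omega$. Then the
restrictions of the functions $\Delta\psi$, $\psi\in C_c^\infty(W)$, are dense in
$L^m(W\cap\Omega)$.
\end{lemma}
\begin{proof}
Let $f\in L^{m/(m-1)}(W\cap\Omega)$ annihilate all of them, and extend it by zero to $W$.
Then $f$ is harmonic in $W$ and vanishes on $W\setminus\overline\Omega$. By unique
continuation \cite{Ar}, $f=0$.
\end{proof}

Next, let $b$ be a convex exhaustion function on a complete manifold $N$; see \cite{GS} for
background. It is locally Lipschitz, and $b\circ u$ is subharmonic if $u$ is harmonic. A
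\emph{subgradient} at $y$ is a vector $p$ such that $b(\exp_y\zeta)\geq b(y)+\g{p}{\zeta}$
for all $\zeta\in T_yN$. The subgradients form a non-empty compact convex set, which is
upper semicontinuous in $y$ and does not contain $0$ when $b(y)>\min b$. So a partition of
unity gives a smooth vector field on $\{b>\min b\}$ along whose flow $b$ increases, at a
rate which is locally bounded away from zero. Consequently, for $t>\min b$ the set
$\{b=t\}$ is a compact topological hypersurface, and $\{b\geq t\}$ is homeomorphic to
$\{b=t\}\times[0,\infty)$.

We end with the obstruction, which is that of \cite[Proposition 1]{AG}.

\begin{proposition}\label{p1}
Assume that, outside a compact set, $N$ is a finite union of cylindrical ends. Then no
hyperbolic manifold admits a proper harmonic map into $N$.
\end{proposition}
\begin{proof}
Let $\varphi:M\to N$ be proper and harmonic. Let $h$ be its composition with the function
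which is the coordinate of $[0,\infty)$ on each end and is zero elsewhere. For large $a$
the set $A=\{h\leq a\}$ is compact and non-empty. Outside $A$, the function $h$ is harmonic
and tends to infinity. If $s>0$ is superharmonic, the minimum principle gives
$s+\eta(h-a)\geq\min_As$ on $M\setminus A$ for every $\eta>0$. So $s$ attains its minimum,
and it is constant.
\end{proof}

\section{Existence of harmonic maps.}\label{s3}

In this Section we assume Lemmas \ref{l1} and \ref{l2}.\vspace{3mm}

\noindent{\it Proof of Theorem \ref{t1}.} Take an exhaustion
$K=K_0\subseteq K_1\subseteq\ldots$ of $M$ by Runge compact sets, and put $u_0=u$. Suppose
that $u_j$ is a continuous twisted map on $M$ which is harmonic near $K_j$. Lemma \ref{l1}
gives a harmonic twisted map on a neighborhood of $K_{j+1}$ whose distance to $u_j$ on
$K_j$ is less than $2^{-j-2}\eps$. Joining it to $u_j$ along geodesics by means of a
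cut-off function, we get a continuous twisted map $u_{j+1}$ on $M$ which agrees with it
near $K_{j+1}$. The sequence $u_j$ converges locally uniformly, and its limit is the
required map.\hfill$\square$\vspace{3mm}

\noindent{\it Proof of Corollary \ref{c1}.} Continuous twisted maps exist because $X$ is
contractible. So the existence statements are the case $K=\emptyset$ of Theorem \ref{t1}.
A harmonic metric on a flat bundle of rank $r$ is a harmonic twisted map into
$GL(r,\C)/U(r)$ or $GL(r,\R)/O(r)$.

To get a dense image, fix a dense sequence $y_j$ in $N$. Before the $j$-th step of the
previous proof, choose a small closed ball $B_j$ disjoint from $K_j$, and change $u_j$ by a
homotopy supported near $B_j$ so that it equals $y_j$ on a neighborhood of $B_j$. Then
replace $K_j$ by the Runge set $K_j\cup B_j$, and choose $K_{j+1}$ containing it. The limit
maps $B_j$ to within $2^{-j}\eps$ of $y_j$.\hfill$\square$\vspace{3mm}

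\noindent{\it Proof of Theorem \ref{t2}.} Exhaust $M$ by connected smooth compact Runge
domains $M_j\subseteq\Int M_{j+1}$, $j\geq1$, and put $M_0=\emptyset$. We construct smooth
harmonic maps $u_j:M_j\to X$ and Runge sets $K_j\supseteq M_{j-1}$, each obtained by
removing a thin collar from $M_j$, such that
\begin{itemize}
\item[(p1)] $|u_j|>j$ on $M_j\setminus\Int K_j$, and $u_j|_{\partial M_j}$ is homotopic to a
constant in $\{|y|>j\}$,
\item[(p2)] $\dist(u_{j+1},u_j)<\eps_j$ on $K_j$,
\item[(p3)] $|u_{j+1}|>j$ on $M_{j+1}\setminus\Int K_j$.
\end{itemize}
Here $\eps_j\in(0,2^{-j})$ may be chosen freely once $u_j$ is known.

Let $u_1$ be a constant with $|u_1|>1$. Given $u_j$, we extend it continuously to $M$ by
running the homotopy of (p1) along an outer collar of $M_j$ and keeping it constant beyond.
On $M\setminus\Int K_j$ this extension is homotopic to a constant in $\{|y|>j\}$. Apply
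Lemma \ref{l1} with $R=j$ and $\Omega\supseteq M_{j+1}$. Then apply Lemma \ref{l2} on
$M_{j+1}$ with $K=K_j$, $b(y)=|y|$, $t_0=j$ and $t_1=j+1$. This is allowed because the
geodesic spheres of $X$ are strictly convex. The resulting map $u_{j+1}$ satisfies (p2) and
(p3). It also satisfies (p1) for a thin enough collar, since the inclusion of
$\{|y|>j+1\}$ in $\{|y|>j\}$ is a homotopy equivalence.

By (p2) the sequence converges to a harmonic map $\varphi:M\to X$. By (p2) and (p3),
$|\varphi|\geq j-1$ on $K_{j+1}\setminus K_j$. Hence $\varphi$ is proper.

Now let $\dim X\geq2m+1$. The Jacobi operator of $u_j$ is the connection Laplacian plus a
term of order zero. It has the unique continuation property, so the linear Runge theorem
\cite{La,Ma} applies to it. Therefore the Jacobi fields on $M_j$ realize every $1$-jet at a
point of $K_j$, and every pair of values at two distinct points of $K_j$. The Dirichlet
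problem for this operator is invertible, because the curvature is non-positive. So, by the
implicit function theorem, every finite dimensional space of Jacobi fields is tangent to a
smooth family of harmonic maps. Whitney's general position argument, applied to these
families, gives an arbitrarily small perturbation of $u_j$ which is an immersion on $K_j$,
and then one which is an embedding on $K_j$. We make this perturbation at each step;
(p1)--(p3) are open conditions. Uniform convergence of harmonic maps implies $C^1$
convergence in the interior. Thus, if the $\eps_j$ decrease fast enough, $\varphi$ is a
proper injective immersion.\hfill$\square$\vspace{3mm}

\noindent{\it Proof of Theorem \ref{t3}.} Clearly 2 implies 1. If $N$ has more than one
end, it is the product of $\R$ and a closed manifold, by the splitting theorem. So, if one
end of $N$ is cylindrical then all of them are, and Proposition \ref{p1} shows that 1
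implies 3.

Assume 3. By Cheeger and Gromoll \cite{CG}, $N$ has a convex exhaustion function $b$, and
we may suppose that $\min b=0$. Let $H$ be a component of $\{b=t\}$, $t>0$. It is the
boundary of a non-compact component of $\{b\geq t\}$. By a theorem of Kasue \cite{Ka}, a
complete connected non-compact manifold of non-negative Ricci curvature with compact
totally geodesic boundary $H$ is isometric to $H\times[0,\infty)$. So $H$ is not totally
geodesic, and Lemma \ref{l2} applies for every $t_0>0$.

Let $u_1:\overline M\to N$ be a constant with $b\circ u_1>1$. Suppose that $u_j$ is
harmonic and $b\circ u_j>j$ on $\partial M$. Choose a compact set $K_j\subseteq M$ which
contains $K_{j-1}$ and all the points at distance at least $1/j$ from $\partial M$, and
such that $b\circ u_j>j$ outside $\Int K_j$. Lemma \ref{l2} gives a harmonic map $u_{j+1}$,
as close as we wish to $u_j$ on $K_j$, with $b\circ u_{j+1}>j$ outside $\Int K_j$ and
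$b\circ u_{j+1}>j+1$ on $\partial M$. If the errors decrease fast enough, the sequence
converges to a harmonic map $\varphi:M\to N$ with $b\circ\varphi\geq j-1$ on
$K_{j+1}\setminus K_j$. This map is proper.\hfill$\square$\vspace{3mm}

\noindent{\it Proof of Corollary \ref{c2}.} A cylindrical end of a surface contains simple
closed geodesics. Conversely, let $N$ contain one. If $N$ is not simply connected, it is a
flat cylinder or a flat M\"obius band. Otherwise the exterior of the geodesic is a
cylindrical end, by Kasue's theorem. Now apply Theorem \ref{t3}.\hfill$\square$

\begin{remark}
The construction in the proof of Theorem \ref{t3} works for every target satisfying the
hypotheses of Lemma \ref{l2}. On the other hand, our proof of Lemma \ref{l1} needs
non-positive curvature. We do not know whether Theorem \ref{t1} holds for all complete
targets, nor whether statement 2 of Theorem \ref{t3} extends to all open sources.
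\end{remark}

\section{Proof of Lemma \ref{l1}.}\label{s4}

We prove the Lemma with $5\eps$ in place of $\eps$. Fix a relatively compact smooth open
domain $\Omega'\supseteq\overline\Omega$, and a triangulation of $M$. If it is fine enough,
$K$ has a Runge compact neighborhood $K'$ which is a union of $m$-simplices and near which
$u$ is harmonic. Let $Z$ be a finite union of $m$-simplices with
$K'\cup\overline{\Omega'}\subseteq\Int Z$. In case 2 of the Lemma we take $\eps$ so small
that
\begin{equation}\label{margin}
|u|>R+10\eps\qquad\mbox{on }Z\setminus\Int K.
\end{equation}

\noindent{\bf Step 1. A retraction whose fibers leave $\Omega'$.} Since $K'$ is Runge, the
$m$-simplices of $Z$ not contained in $K'$ can be listed as $\sigma_1,\ldots,\sigma_l$ in
such a way that each $\sigma_i$ shares an $(m-1)$-face $F_i$ with an $m$-simplex outside
$Z$ or with some $\sigma_j$, $j<i$. Put $Z_0=Z$, and obtain $Z_i$ from $Z_{i-1}$ by
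removing the interiors of $\sigma_i$ and $F_i$. Let $r_i:Z_{i-1}\to Z_i$ be the retraction
given, in an affine copy of $\sigma_i$, by the radial projection from a point just outside
the barycenter of $F_i$. The map $r=r_l\circ\cdots\circ r_1:Z\to Z$ satisfies
\begin{itemize}
\item[(a1)] $r$ is homotopic to the identity through maps which fix $K'$ pointwise and
preserve $Z\setminus\Int K'$.
\item[(a2)] Every interior point of a simplex $\sigma_i$ is joined to $\partial Z$ by an arc
in $Z\setminus K'$ on which $r$ is constant.
\end{itemize}
For (a2), follow the fiber of $r_i$ up to an interior point of $F_i$. If $F_i$ is a face of
$\sigma_j$, $j<i$, the fiber of $r_j$ over that point leads to an interior point of $F_j$,
and so on.

The homotopy of (a1) identifies our flat bundle over $Z$ with its pull-back by $r$. So
$u_1=u\circ r$ is a continuous twisted map on $Z$, equal to $u$ on $K'$. Choose a smooth
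twisted map $u_2$ with $\dist(u_2,u_1)<\eps$ on $Z$ and $u_2=u$ near $K'$.\vspace{3mm}

\noindent{\bf Step 2. Making the map constant on most of $\Omega'\setminus K'$.} Cover $Z$
by finitely many small open balls $B_a$ on which $u$ has oscillation less than $\eps$. For
generic radii the sets $r^{-1}(\partial B_a)$ have measure zero. Then the disjoint open
sets
$$
O_a=(\Omega'\setminus K')\cap r^{-1}\Big(B_a\setminus\bigcup_{a'<a}\overline B_{a'}\Big)
$$
have full measure in $\Omega'\setminus K'$. Over $O_a$ the flat bundle is trivial, and
$u_1$ is an ordinary map of oscillation less than $\eps$. By (a2), every component of $O_a$
meets $\Omega'\setminus\overline\Omega$.

Hence we can choose finitely many pairwise disjoint, connected, smooth compact domains
$D_j$, with union $D$, such that
\begin{itemize}
\item[(b1)] each $D_j$ lies in some $O_a$ and is not contained in $\overline\Omega$,
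\item[(b2)] the Green potential in $\Omega'$ of $|\tau(u_2)|\,1_{\Omega'\setminus D}$ is less
than $\eps$.
\end{itemize}
Indeed, $\tau(u_2)$ is bounded and vanishes on $K'$, and the measure of
$\Omega'\setminus(K'\cup D)$ can be made as small as we wish.

Let $q_j$ be a value of $u_1$ on $D_j$. Define $v=q_j$ on $D_j$. On
$\overline{\Omega'}\setminus\Int D$ let $v$ be the harmonic twisted map which equals $q_j$
on $\partial D_j$ and $u_2$ on $\partial\Omega'$. By (\ref{dist}), (b2) and the maximum
principle, $\dist(v,u_2)<3\eps$. Therefore
\begin{equation}\label{vu}
\dist(v,u_1)<4\eps\qquad\mbox{on }\overline{\Omega'}.
\end{equation}
Let $S=\partial D$, with area measure $dS$ and unit normal $\nu$ pointing into $D$. Then
$\tau(v)=-\xi\,dS$, where $\xi$ is the derivative $\partial_\nu v$ computed from outside
$D$. On $\partial D_j$ it is a smooth map into the fixed vector space $T_{q_j}X$.
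\vspace{3mm}

\noindent{\bf Step 3. The channels.} Let $n=\dim X$. For each $j$ fix a basis
$e_1,\ldots,e_n$ of $T_{q_j}X$ formed by unit vectors, and write $\xi=\sum\xi^ae_a$ on
$\partial D_j$. In case 2 we require that
\begin{equation}\label{geod}
|\exp_{q_j}(se_a)|>R+9\eps\qquad\mbox{for all }s\in\R,\ a=1,\ldots,n.
\end{equation}
This is possible. The unit vectors whose geodesic meets the closed ball of radius $R+9\eps$
form a closed set. By (\ref{margin}) and the convexity of $|y|$, this set contains no
vector tangent to the sphere through $q_j$. As $n\geq2$, its complement is a non-empty open
set, and so it contains a basis.

Given an integer $k\geq1$, triangulate $S$ by simplices of diameter less than $1/k$. Inside
each $(m-1)$-simplex $A$ choose $n$ disjoint closed $(m-1)$-balls, each of area at least
$|A|/(2n)$. On the $a$-th ball take a smooth function $g$, supported in its interior, with
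$\int g\,dS=\int_A\xi^a\,dS$ and $|g|\leq4n\sup|\xi^a|$. List all these balls as $A_i$,
their functions as $g_i$, and the corresponding basis vectors as $E_i$. Then
\begin{equation}\label{weak}
h_k=\sum_ig_iE_i-\xi\quad\mbox{is uniformly bounded and tends weakly to $0$ in }L^2(S),
\end{equation}
because it has zero mean on every simplex.

By (b1) there are pairwise disjoint simple arcs, one starting at each $A_i$, which then run
in $\Int D$ and end outside $\overline\Omega$. This is true also for $m=2$, since an arc
with only one end on the boundary does not disconnect a surface. Thicken the union of $A_i$
and its arc to a relatively open subset $W_i$ of $D$, so that the $W_i$ are pairwise
disjoint and each $W_i\setminus S$ is connected. There is a smooth function $\phi_i$ on
$D$, with compact support in $W_i$, such that
\begin{itemize}
\item[(c1)] $\phi_i=0$ and $\partial_\nu\phi_i=g_i$ on $S$,
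\item[(c2)] $\sum_i\|\Delta\phi_i\|_{L^m(W_i\cap\Omega)}<1/k$.
\end{itemize}
To see it, start with any function satisfying (c1), and subtract a suitable element of
$C_c^\infty(W_i\setminus S)$ given by Lemma \ref{l3}.

We define the Lipschitz twisted map
$$
v_k=\exp_{q_j}(\phi_iE_i)\quad\mbox{on }W_i\subseteq D_j,\qquad v_k=v\quad\mbox{elsewhere}.
$$
On $W_i$ it is the composition of $\phi_i$ with a unit speed geodesic, so
$|\tau(v_k)|=|\Delta\phi_i|$ on $W_i\setminus S$. Thus (c1) and (c2) give, in $\Omega$,
\begin{equation}\label{tension}
\tau(v_k)=h_k\,dS+f_k,\qquad\|f_k\|_{L^m(\Omega)}<1/k.
\end{equation}

\noindent{\bf Step 4. The correction.} Let $w_k$ be the harmonic twisted map on $\Omega$
which agrees with $v_k$ on $\partial\Omega$. Put $d_k=\dist(v_k,w_k)$ and
$V_k=\exp_{v_k}^{-1}w_k$. We claim that
\begin{equation}\label{claim}
d_k\longrightarrow0\qquad\mbox{uniformly on }\overline\Omega.
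\end{equation}
Let $p=\G[C\,dS]$ in $\Omega$, where $C$ bounds all the $|h_k|$. By (\ref{dist}) and
(\ref{tension}),
\begin{equation}\label{sub}
d_k-p-\G[|f_k|]\quad\mbox{is subharmonic and vanishes on }\partial\Omega.
\end{equation}
Since $\G[|f_k|]\to0$ uniformly, the functions $d_k$ are uniformly bounded.

Now we integrate the first inequality of (\ref{dist}) against
$\min\{1,\dist(\cdot,\partial\Omega)/s\}$ and let $s\to0$. The left hand side tends to zero
by Hardy's inequality, as $d_k\in H^1_0(\Omega)$. We get
\begin{equation}\label{energy}
\int_\Omega|dv_k-P\,dw_k|^2\leq\int_{S\cap\Omega}\g{V_k}{h_k}\,dS+\int_\Omega d_k|f_k|.
\end{equation}
The right hand side is bounded. On $\Omega\setminus D$ the map $v_k=v$ does not depend on
$k$. So $w_k$ has bounded energy there, and $V_k$ is bounded in $H^1\cap L^\infty$ on that
set. By the compactness of the trace operator, used locally along $S\cap\Omega$, the
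restrictions of $V_k$ are relatively compact in $L^2(S\cap\Omega)$. Hence, by (\ref{weak})
and (\ref{tension}), the right hand side of (\ref{energy}) tends to zero. It follows that
$d_k\to0$ in $H^1_0(\Omega)$.

The subharmonic functions in (\ref{sub}) therefore converge in $L^1$ to the continuous
function $-p$. By Hartogs' lemma, $d_k\to0$ uniformly on compact subsets of $\Omega$. Near
$\partial\Omega$ we use that $d_k\leq p+o(1)$ and $p|_{\partial\Omega}=0$. This proves
(\ref{claim}).

Finally, take $w=w_k$ with $d_k<\eps$. On $K$ we have $v_k=v$ and $u_1=u$, so (\ref{vu})
gives $\dist(w,u)<5\eps$. In case 2, consider on $\Omega\setminus\Int K$ the following
homotopies: from $w$ to $v_k$ along geodesics, from $v_k$ to $v$ by multiplying the
$\phi_i$ by a factor in $[0,1]$, from $v$ to $u_1$ along geodesics, and from $u_1$ to $u$
by (a1). By (\ref{margin}), (\ref{vu}) and (\ref{geod}), all of them stay in $\{|y|>R\}$.
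This proves Lemma \ref{l1}.\hfill$\square$

\section{Proof of Lemma \ref{l2}.}\label{s5}

We first show that the boundary values of a harmonic map can be split between the two ends
of short geodesics, with almost no effect in the interior. It is essential that the
permitted length does not depend on the map. We use the following data:
\begin{itemize}
\item[(d1)] smooth compactly supported vector fields $T,Y$ on $N$ with $|T|,|Y|\leq\delta$,
and the flow $\Phi^s$ of $Y$,
\item[(d2)] a compact smooth region $\Gamma\subseteq\partial M$, and smooth functions
$\sigma_k:\partial M\to[-1,1]$ supported in $\Gamma$, such that $\sigma_k\to0$ weakly and
$|\sigma_k|\to1$ in measure on $\Gamma$,
\item[(d3)] smooth functions $\alpha_k:\partial M\to[0,1]$ which tend to $0$ in measure.
\end{itemize}
For a map $y:\partial M\to N$ we put
$\Psi_k(y)=\Phi^{\alpha_k}\big(\exp_y(\sigma_kT(y))\big)$.

\begin{lemma}\label{l4}
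Let $L\subseteq N$ be compact. There are constants $c=c(m)$ and $\delta_0=\delta_0(L,m)>0$
with the following property. Let $u:\overline M\to L$ be a smooth harmonic map, and take
data {\rm(d1)--(d3)} with $\delta\leq\delta_0$. Then, for large $k$, there exist smooth
harmonic maps $u_k:\overline M\to N$ such that
\begin{enumerate}
\item $u_k=\Psi_k(y_k)$ on $\partial M$, where $y_k\to u|_{\partial M}$ uniformly,
\item $\dist(u_k,u)\leq c\,\delta$ on $\overline M$,
\item $u_k\to u$ uniformly on compact subsets of $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
We look for $u_k$ in the form $\exp_uV$, where $V$ is a section of $u^*TN$. Let $\Delta$ be
the connection Laplacian. For small $|V|$, the chain rule gives
$$
(d\exp_u)_V^{-1}\,\tau(\exp_uV)=\Delta V+Q(V)+B(V).
$$
Here $Q(V)$ is quadratic in $\nabla V$, and its coefficients are the Christoffel symbols,
at the point $V$, of normal coordinates centered at $u(x)$. They vanish at $V=0$, and their
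Lipschitz constant depends only on $L$. The term $B(V)$ is a smooth function of
$(x,V,\nabla V)$, affine in $\nabla V$, with $B(0)=0$. Its size depends on $u$. The Jacobi
operator is $J=\Delta+B'(0)$, and $B'(0)$ has order zero.

{\it (i) The equation without $B$.} Let $\rho=\min\{\dist(\cdot,\partial M),r_0\}$. We take
$r_0\leq1$ so small, depending on $\overline M$ and $u$, that the interior estimate
$\rho|\nabla V|\leq C(\sup|V|+\sup\rho^2|\Delta V|)$ holds with $C=C(m)$. Define the norms
$$
\|V\|=\sup|V|+\sup\rho|\nabla V|+\big(\sup\G[|\nabla V|^2]\big)^{1/2},\qquad
[F]=\sup\rho^2|F|+\sup\G[|F|],
$$
which are similar to the Carleson type norms of \cite{KT}. If $V$ is bounded and
$\limsup|V|\leq a$ at almost every point of $\partial M$, then
\begin{equation}\label{linear}
\|V\|\leq c_0\,(a+[\Delta V]),\qquad c_0=c_0(m).
\end{equation}
Indeed, $|V|-\G[|\Delta V|]$ is subharmonic and bounded above, which gives
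$\sup|V|\leq a+[\Delta V]$. The last term of $\|V\|$ is then estimated by means of
$2|\nabla V|^2=\Delta|V|^2-2\g{V}{\Delta V}$. Moreover, by the Cauchy--Schwarz inequality,
\begin{equation}\label{cubic}
[Q(V)-Q(V')]\leq C(L,m)\,(\|V\|+\|V'\|)^2\,\|V-V'\|.
\end{equation}

Let $\F$ be the Banach space of measurable sections with finite norm
$\|f\|_\F=\sup\rho^{5/4}|f|$. Since $\G[\rho^{-5/4}]=O(\rho^{3/4})$, we have
$[f]\leq C\|f\|_\F$. A section with smooth boundary values and Laplacian in $\F$ is
continuous on $\overline M$ and has $|\nabla V|=O(\rho^{-1/4})$. So it belongs to $H^1$,
and $Q(V)\in\F$.

Put $c=5c_0$. Let $\xi$ be a smooth section over $\partial M$ with $|\xi|\leq3\delta$, and
let $f\in\F$ with $[f]\leq\delta$. If $\delta_0$ is small in terms of $L$ and $m$, then
(\ref{linear}) and (\ref{cubic}) show that the iteration $V_0=0$,
$\Delta V_{j+1}=-Q(V_j)-f$, $V_{j+1}|_{\partial M}=\xi$ converges to a solution
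$V(\xi,f)$ of
\begin{equation}\label{aux}
\Delta V+Q(V)=-f,\qquad V|_{\partial M}=\xi,\qquad\|V\|\leq c\,\delta.
\end{equation}
This solution is continuous on $\overline M$ and is a Lipschitz function of $(\xi,f)$. It
is unique, even among the solutions which have the limit $\xi$ only at almost every
boundary point. It also belongs to $H^1$. For this, multiply the equation for
$V_{j+1}-V_1$ by that same section, to get
$\int|\nabla(V_{j+1}-V_1)|^2\leq C(L,m)\delta^2\int|\nabla V_j|^2$; so the energies of the
$V_j$ are bounded.

The solutions of (\ref{aux}) are bounded in $C^{1,1/2}$ on compact subsets of $M$, and they
satisfy $|B(V)|\leq C/\rho$. Hence the sections $B(V)$ form a relatively compact subset of
$\F$, and $C^1_{\rm loc}$ convergence of the $V$ implies convergence of the $B(V)$ in $\F$.

Let $E$ be the finite dimensional space of the normal derivatives along $\partial M$ of the
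Jacobi fields which vanish on $\partial M$. For $(\eta,f)$ in a small closed ball
$\mathcal B$ around the origin of $E\times\F$, we define
$$
\xi_k(\eta)=\exp_u^{-1}\Psi_k(\exp_u\eta),\qquad
\Theta_k(\eta,f)=B\big(V(\xi_k(\eta),f)\big),\qquad
\Theta(\eta,f)=B\big(V(\eta,f)\big).
$$
Note that $|\xi_k(\eta)|\leq3\delta$. The map $\exp_uV(\xi_k(\eta),f)$ is harmonic if
$f=\Theta_k(\eta,f)$.

{\it (ii) The oscillations average out.} Let $(\eta_k,f_k)\in\mathcal B$, with
$\eta_k\to\eta$ and $f_k\to f$ weakly$^*$. We claim that
\begin{equation}\label{average}
V_k:=V(\xi_k(\eta_k),f_k)\longrightarrow V(\eta,f)\qquad\mbox{in }C^1_{\rm loc}(M).
\end{equation}
Any limit $V$ of a subsequence satisfies the equation and the bound in (\ref{aux}). By
uniqueness, it is enough to show that $z=\exp_uV$ tends to $y_0=\exp_{u(x_0)}\eta(x_0)$ at
every point $x_0\in\partial M\setminus\partial\Gamma$.

Put $y_\pm=\exp_{y_0}(\pm T(y_0))$ if $x_0\in\Gamma$, and $y_\pm=y_0$ otherwise. The maps
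$z_k=\exp_uV_k$ satisfy $|\tau(z_k)|\leq C|B(V_k)-f_k|\leq C\rho^{-5/4}$. On a fixed
neighborhood of $x_0$ they take values in the ball of radius $2c\delta$ around $u(x_0)$. If
$\delta_0$ is small, the functions $\dist(\cdot,y_\pm)$ are convex on that ball. So, near
$x_0$,
$$
\Delta\dist(z_k,y_\pm)\geq-C\rho^{-5/4}.
$$
By (d2), the characteristic functions of $\{\sigma_k>0\}$ and $\{\sigma_k<0\}$ both tend
weakly to $1/2$ on $\Gamma$. Together with (d3), this shows that the boundary values of
$\dist(z_k,y_\pm)$ converge weakly near $x_0$ to a continuous function, whose value at
$x_0$ is $\frac12\dist(y_+,y_-)$. We now compare with the Poisson integral in a small
smooth subdomain of $M$ whose boundary contains a neighborhood of $x_0$ in $\partial M$.
Letting $k\to\infty$ and then $x\to x_0$, we obtain
$$
\limsup_{x\to x_0}\dist(z(x),y_\pm)\leq\tfrac12\dist(y_+,y_-).
$$
The only point within that distance of both $y_+$ and $y_-$ is their midpoint $y_0$. This
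proves (\ref{average}).

The same argument with $T=Y=0$ gives $V(\eta_k,f_k)\to V(\eta,f)$. Every sequence in
$\mathcal B$ has a subsequence which converges as above. Therefore
\begin{equation}\label{uniform}
\sup_{\mathcal B}\|\Theta_k-\Theta\|_\F\longrightarrow0.
\end{equation}

{\it (iii) Solving $f=\Theta_k(\eta,f)$.} The map $\Theta$ vanishes at the origin and is
differentiable there. Its derivative is the compact operator $\Theta'(\eta,f)=B'(0)V$,
where $\Delta V=-f$ and $V|_{\partial M}=\eta$. So
$$
\Lambda(\eta,f):=f-\Theta'(\eta,f)=-JV
$$
is a Fredholm operator from $E\times\F$ to $\F$. Let us see that it is onto. Any $g\in\F$
belongs to $H^{-1}$, by Hardy's inequality. The problem $JV=-g$, $V|_{\partial M}=\eta$ is
solvable if and only if $\int_M\g{g}{U}=\int_{\partial M}\g{\eta}{\partial_\nu U}$ for all
Jacobi fields $U$ vanishing on $\partial M$, where $\nu$ is the outer normal. By unique
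continuation \cite{Ar}, the map $U\mapsto\partial_\nu U$ is injective. So these conditions
hold for some $\eta\in E$. The solution $V$ is bounded by elliptic regularity, and
$f=g+B'(0)V\in\F$ satisfies $\Lambda(\eta,f)=g$.

Let $\mathcal R$ be a bounded right inverse of $\Lambda$. For $(\eta,f)=\mathcal Rg$, our
equation becomes
$$
g=(\Theta_k-\Theta')(\mathcal Rg).
$$
The right hand side is a continuous compact map of $g$. For every small $s>0$, it sends the
closed ball of radius $s$ into itself once $k$ is large, by (\ref{uniform}) and the
differentiability of $\Theta$. So Schauder's theorem gives solutions $(\eta_k,f_k)\to0$.

The maps $u_k=\exp_uV(\xi_k(\eta_k),f_k)$ are harmonic and continuous on $\overline M$, and
they have finite energy and smooth boundary values. Thus they are smooth on $\overline M$.
Statements 1 and 2 hold with $y_k=\exp_u\eta_k$, and statement 3 follows from
(\ref{average}), because $V(0,0)=0$.
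\end{proof}

We now prove Lemma \ref{l2}. Fix $t_2>\max\{t_1+1,\max b\circ u\}$, and put
$L=\{b\leq t_2\}$. Let $\A$ be the set of smooth harmonic maps
$w:\overline M\to\{b<t_2\}$ which satisfy conditions 1, 2 and 3 of the Lemma. It contains
$u$. Define
$$
t=\sup_{w\in\A}\ \min_{\partial M}b\circ w\ >\ t_0.
$$
We must show that $t>t_1$. Assume that $t\leq t_1$, and let $\Sigma=\{b=t\}$.

Let $\ell\geq1$ be a Lipschitz constant for $b$ on the $1$-neighborhood of $L$. By Section
\ref{s2}, there are constants $a,\mu\in(0,1)$ and a smooth compactly supported vector field
$Y_0$, with $|Y_0|\leq1$, along whose flow $b$ never decreases, and increases at rate at
least $a$ on $\{|b-t|\leq\mu\}$. Choose $\delta\leq\delta_0(L,m)$ with
\begin{equation}\label{delta}
(c+3)\,\ell\,\delta<\min\{\mu,\,t-t_0\},
\end{equation}
and put $Y=\delta Y_0$ and $\delta'=a\delta/(3\ell)$. Then
\begin{equation}\label{flow}
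\Phi^1\big(\{b>t-2\ell\delta'\}\big)\subseteq\{b>t\}.
\end{equation}

We say that an open set $O\subseteq N$ is \emph{forbidden} if
\begin{itemize}
\item[(e1)] $\{b>t\}\subseteq O\subseteq\{b>t-\ell\delta'\}$,
\item[(e2)] $\Phi^s(O)\subseteq O$ for all $s\geq0$,
\item[(e3)] no map $w\in\A$ satisfies $w(\partial M)\subseteq O$.
\end{itemize}
The set $\{b>t\}$ is forbidden, by the definition of $t$. Since $\partial M$ is compact,
the union of a chain of forbidden sets is forbidden. So there is a maximal forbidden set
$O$. It does not contain $\Sigma$. Otherwise it would contain $\{b>t'\}$ for some $t'<t$,
and (e3) would contradict the definition of $t$.

\begin{lemma}\label{l5}
Let $y\in\Sigma\setminus O$. There is no vector $\zeta\in T_yN$ with $|\zeta|<\delta'$ such
that both $\exp_y\zeta$ and $\exp_y(-\zeta)$ belong to $O$.
\end{lemma}
\begin{proof}
Suppose there is one, and extend it to a compactly supported vector field $T$ with
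$|T|<\delta'$. Let $\beta$ be the open set swept out by a small neighborhood of $y$ in
$\Sigma$ under $\Phi^s$, for $|s|$ small. We can assume that
$$
|b(z)-t|<\ell\delta'\quad\mbox{and}\quad\exp_z(\pm T(z))\in O,\qquad\mbox{for all }z\in\beta.
$$
The set $O\cup\beta$ satisfies (e1) and (e2). By maximality, some $w\in\A$ maps
$\partial M$ into $O\cup\beta$.

Choose a compact smooth region $\Gamma\subseteq\partial M\cap w^{-1}(\beta)$ whose interior
contains the compact set $\partial M\setminus w^{-1}(O)$. Take $\sigma_k$ as in (d2), such
that the closure of $\{x\in\Gamma:|\sigma_k(x)|\neq1\}$ has measure tending to zero. Take
$\alpha_k$ as in (d3), equal to $1$ on that closure and supported in $w^{-1}(\beta)$. Lemma
\ref{l4}, applied to $w$, gives harmonic maps $w_k$ with boundary values $\Psi_k(y_k)$. For
large $k$ we have $y_k(\Gamma)\subseteq\beta$ and
$y_k(\partial M\setminus\Int\Gamma)\subseteq O$. We check that $w_k(x)\in O$ for every
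$x\in\partial M$, in three cases.\\[2mm]
(i) Let $x\notin\Gamma$. Then $\sigma_k(x)=0$ and $y_k(x)\in O$, and we use (e2).\\[2mm]
(ii) Let $x\in\Gamma$ and $|\sigma_k(x)|=1$. Then $\exp_{y_k}(\sigma_kT(y_k))\in O$ at $x$,
and we use (e2) again.\\[2mm]
(iii) Let $x\in\Gamma$ and $|\sigma_k(x)|\neq1$. Then $\alpha_k(x)=1$, and
$b>t-2\ell\delta'$ at the point $\exp_{y_k}(\sigma_kT(y_k))$. So we use (\ref{flow}).
\vspace{2mm}

It remains to see that $w_k\in\A$ for large $k$, which will contradict (e3). Condition 1
follows from the locally uniform convergence $w_k\to w$. On a fixed collar of $\partial M$
we have $b\circ w>t-\ell\delta'$ and $\dist(w_k,w)\leq c\delta$. So, by (\ref{delta}), the
short geodesics from $w$ to $w_k$ lie in $\{b>t_0\}$ there. This gives condition 3, and
also condition 2 on the collar. Outside the collar, condition 2 follows from the
convergence.

Finally, $b\circ w_k<t_2$ on $\partial M$ for large $k$. Indeed, on $w^{-1}(\beta)$ we have
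$b\circ w_k\leq t+3\ell\delta+o(1)$, and elsewhere $w_k=y_k$. By the maximum principle,
$b\circ w_k<t_2$ on $\overline M$.
\end{proof}

Let $y\in\Sigma\setminus O$, and let $p\neq0$ be a subgradient of $b$ at $y$. Take
$\zeta\perp p$ with $|\zeta|<\delta'$, so that $b(\exp_y(\pm\zeta))\geq t$. Suppose that
$\exp_y\zeta\in O$. For small $s>0$ the point $\Phi^s(\exp_y(-\zeta))$ lies in
$\{b>t\}\subseteq O$, and it equals $\exp_y(-\zeta')$ with $\zeta'$ close to $\zeta$. Then
$\exp_y\zeta'\in O$ too, which contradicts Lemma \ref{l5}. Hence $\exp_y\zeta\notin O$, and
so $\exp_y\zeta\in\Sigma\setminus O$.

Thus $\Sigma\setminus O$ contains the smooth hypersurface
$\{\exp_y\zeta:\zeta\perp p,\ |\zeta|<\delta'\}$, whose second fundamental form vanishes at
$y$. By invariance of domain, this hypersurface is a neighborhood of $y$ in $\Sigma$.
Therefore the non-empty closed set $\Sigma\setminus O$ is a union of components of
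$\Sigma$, and it is smooth and totally geodesic. This contradicts the hypothesis on $b$. So
$t>t_1$, and Lemma \ref{l2} is proved.\hfill$\square$

\end{document}
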